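\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\Qb}{\overline{\Q}_\ell}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\begin{document}

\title[Non-normal solvable base change]{On non-normal solvable base
change\\ for cohomological cusp forms on $GL(n)$}
\author{Claude}
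\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F70; Secondary 11F75, 11F80, 11R39}

\begin{abstract}
We prove that a regular algebraic, essentially self-dual cusp form on
$GL(n)$, $n$ odd, over a totally real field has a base change to every
finite extension with solvable Galois closure. The extension need not
be totally real or CM. In arbitrary rank, for forms which stay
cuspidal, we obtain base change for $SL(n)$. As a corollary, the even
symmetric power $L$-functions of a non-CM newform, twisted by any
solvable Artin representation, continue meromorphically to the plane.
The proof starts from Rajan's method of descending from the Galois
closure up to a twist, and finds the Satake parameters of the descent
by a monodromy argument in a Taylor--Wiles family.
\end{abstract}

\maketitle

\section{Introduction}

Let $E/F$ be a finite extension of number fields, and let $\pi$ be a
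cuspidal automorphic representation of $GL_n(\A_F)$. At a finite place
$v$ where $\pi$ is unramified, denote by $t_v(\pi)$ its Satake
parameter, a multiset of $n$ complex numbers. A \emph{base change} of
$\pi$ to $E$ is an isobaric automorphic representation $\pi_E$ of
$GL_n(\A_E)$ such that
\begin{equation}\label{bc}
t_w(\pi_E)=t_v(\pi)^{f(w/v)}
\end{equation}
for almost all places $w$ of $E$. Here $v$ is the place below $w$ and
$f(w/v)$ is the residue degree. Langlands' functoriality conjecture
predicts that $\pi_E$ always exists.

Recall that $\pi$ is \emph{regular algebraic} if $\pi_\infty$ has the
infinitesimal character of an irreducible algebraic representation,
and \emph{essentially self-dual} if $\pi^\vee$ is a twist of $\pi$ by a
Hecke character. Our main result is:

\begin{theorem}\label{odd}
Let $F$ be totally real, let $n$ be odd, and let $\pi$ be a regular
algebraic, essentially self-dual, cuspidal automorphic representation
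of $GL_n(\A_F)$. Let $E/F$ be any finite extension with solvable Galois
closure. Then $\pi_E$ exists and is cuspidal.

If $v$ is archimedean, or if $\pi_v$ has a non-zero Iwahori-fixed
vector, then for every $w\mid v$ the Langlands parameter of
$\pi_{E,w}$ is the restriction of that of $\pi_v$.
\end{theorem}

For towers of cyclic extensions, base change is due to Langlands
\cite{L} and to Arthur and Clozel \cite{AC}. Converse theorems give
some non-normal cases of small rank and degree. Jacquet,
Piatetski-Shapiro and Shalika \cite{JPSS} treat cubic extensions, and
Wang \cite{W} has recently treated $GL_2$ and $GL_3$ along quartic
extensions with Galois closure of group $A_4$. If $E$ is totally real
or CM, Theorem \ref{odd} follows from the Galois representations
attached to cusp forms over such fields \cite[Lemma 1.4]{BGHT}.
Dieulefait's non-solvable base change for classical newforms \cite{D}
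also has a totally real target. Over other fields such Galois
representations have not been constructed.

We start from an idea which Rajan \cite{R2} used to produce cohomology
of arithmetic hyperbolic three manifolds. Lift $\pi$ to the Galois
closure $L$ of $E/F$. The lift is $\Gal(L/E)$-invariant, so by
\cite{R1}, \cite{CR} a twist of it comes from a cusp form $\Pi$ over
$E$. The application in \cite{R2} needs only the archimedean and the
Steinberg components of $\Pi$. At an unramified place the construction
determines each Satake parameter only up to its own root of unity, and
our problem is to remove these roots of unity.

To do so we apply Rajan's construction to all the members of a
Taylor--Wiles family through $\pi$. The integral cohomology of $GL_n$
over $E$ shows that the roots of unity can be chosen constant along an
irreducible component of the patched family. This step uses no Galois
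representations over $E$. Two Satake parameters which are congruent
modulo $\ell$ are exchanged by monodromy in the family, so they carry
the same root of unity. Tensoring with a dihedral form makes any
chosen pair congruent. Thus only a scalar remains at each place, and
for odd $n$ it is fixed by self-duality and the central character.

Several of the tools come from elsewhere. Newton and Thorne \cite{NT}
propagate functoriality along components of $\ell$-adic families.
Complexes entered the Taylor--Wiles method with Calegari and Geraghty
\cite{CG}. Our auxiliary primes are those of Thorne \cite{T}, and the
comparison of levels in Lemma \ref{coh} is a variant of one in
\cite{MT}. Tensoring with an induced character is a device of Harris
\cite{H}.

Theorem \ref{odd} has the following analytic consequence.

\begin{corollary}\label{artin}
Let $\pi$ be as in Theorem \ref{odd}, with $n\geq 3$, twisted so as to
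be unitary. Let $S$ consist of the archimedean places and the places
where $\pi$ ramifies. For every Artin representation $\varrho$ of $F$
with solvable image, $L^S(s,\pi\otimes\varrho)$ is meromorphic on $\C$
and has no zero or pole in ${\rm Re}(s)\geq 1$. It is entire if
$\varrho$ is monomial. If $\pi$ has Iwahori-fixed vectors at all
finite places, the completed $L$-function satisfies the expected
functional equation.
\end{corollary}

By \cite{NT}, the theorem and the corollary apply to all the even
symmetric powers of a non-CM newform of weight at least two.

\begin{example}
The field $E=\Q(\sqrt[7]{2})$ is non-normal of prime degree, and has
both real and complex places. None of the earlier base change theorems
quoted above applies to it. By Theorem \ref{odd}, every even symmetric
power of the elliptic curve $X_0(11)$ is automorphic over $E$, with the
correct local component at every place.

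For a second example, take the self-dual cusp form on $GL_{79}$ over
$\Q$ of level one and weight zero found by Boxer, Calegari and Gee
\cite{BCG}. Its base change is an everywhere unramified cusp form of
weight zero over any number field with solvable Galois closure.
\end{example}

\section{General rank}

We deduce Theorem \ref{odd} from a statement valid for every $n$. Let
$F$ be totally real or CM, with maximal totally real subfield $F^+$ and
complex conjugation $c$. Call $\pi$ \emph{polarizable} if
$\pi^c\simeq\pi^\vee\otimes(\chi\circ N_{F/F^+})$ for a Hecke character
$\chi$ of $F^+$ with $\chi_v(-1)$ independent of $v\mid\infty$. Call it
\emph{conjugate self-dual} if $\pi^c\simeq\pi^\vee$.

\begin{theorem}\label{general}
Let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic
representation of $GL_n(\A_F)$. Let $L\supset F$ be a finite solvable
Galois extension of $F^+$ such that $\pi_L$ is cuspidal. Let
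$F\subset E\subset L$, and put $d=[L:E]$.
\begin{enumerate}
\item[(a)] There are a cuspidal representation $\Pi$ of $GL_n(\A_E)$
and roots of unity $\epsilon_w$ such that, for almost all $w$,
\[ t_w(\Pi)=\epsilon_w\, t_v(\pi)^{f(w/v)}. \]
\item[(b)] The representation $\pi$ has a cuspidal base change to $E$
if $\gcd(n,d)=1$. The same holds if $\pi$ is essentially self-dual and
$\gcd(n,d)$ is odd.
\end{enumerate}
\end{theorem}

Part (a) says that \eqref{bc} holds in $PGL_n(\C)$. This is base
change for the constituents of the restriction of $\pi$ to $SL_n$.
Part (b) includes even ranks, for instance for $F=\Q$ and
$E=\Q(\sqrt[7]{2},\sqrt{-7})$, where one can take $d=3$. Outside the
cases in (b) we do not remove the scalars $\epsilon_w$. In particular,
we do not prove Theorem \ref{odd} for even $n$ and arbitrary $E$.

\section{Proof}

We may assume $n\geq2$. We use freely the following facts. Base change
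and automorphic induction in a cyclic extension of prime degree are
compatible with the local Langlands correspondence. A cusp form stays
cuspidal in such an extension exactly when it is not isomorphic to its
twist by a non-trivial character of the extension (\cite{AC},
\cite[Lemma VII.2.6]{HT}). An isobaric representation is determined by
almost all its Satake parameters \cite{JS}. Hecke characters of finite
order, and solvable extensions disjoint from a given extension, can be
prescribed at finitely many places \cite[Lemmas 4.1.1, 4.1.2]{CHT}.

Given a prime $\ell$, identify $\Qb$ with $\C$. A regular algebraic,
polarizable, cuspidal $\sigma$ on $GL_m(\A_F)$ is essentially tempered
at every place. It has a Galois representation
$r(\sigma):G_F\to GL_m(\Qb)$ with distinct Hodge--Tate weights, which
belongs to a compatible system and satisfies local-global compatibility
at all $v\nmid\ell$ (\cite[Theorem 2.1.1]{BGGT}, \cite{Ca}). At an
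unramified place the eigenvalues of Frobenius are
$q_v^{(m-1)/2}t_v(\sigma)$. By \cite[Theorem 1.7]{PT}, $r(\sigma)$ is
irreducible for a set of primes $\ell$ of positive density. If
$r(\sigma)$ is irreducible and $L/F$ is solvable, then
\begin{equation}\label{cusp}
\sigma_L\text{ is cuspidal}\iff r(\sigma)|_{G_L}\text{ is irreducible}.
\end{equation}
Indeed, at each step of a cyclic tower both conditions say that there
is no self-twist, and this is detected by Satake parameters.

\subsection{Descents}\label{descents}
Let $F\subset E\subset L$ be as in Theorem \ref{general}, and put
$H=\Gal(L/E)$. Let $\sigma$ be a cuspidal representation of
$GL_m(\A_F)$ with $\sigma_L$ cuspidal. A \emph{descent} of $\sigma$ is
a pair $(\Sigma,\psi)$, where $\Sigma$ is a cuspidal representation of
$GL_m(\A_E)$, $\psi$ is an $H$-invariant Hecke character of $L$ of
finite order, and
\[ \Sigma_L\simeq\sigma_L\otimes\psi. \]
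It is \emph{normalized} at a place $w$ of $E$ if $\psi$ is trivial at
the places above $w$.

\begin{lemma}\label{descent}
Let $w$ be a finite place of $E$ unramified in $L$. There is a finite
set $\Psi$ of characters, trivial above $w$ and independent of
$\sigma$, such that $\sigma$ has a descent with $\psi\in\Psi$. If
$(\Sigma,\psi)$ is one descent, the others are the pairs
$(\Sigma\otimes\eta,\ \psi\cdot(\eta\circ N_{L/E}))$ with $\eta$ of
finite order.
\end{lemma}

\begin{proof}
By \cite[Theorem 3]{CR}, an $H$-invariant cusp form over $L$ becomes a
base change from $E$ after twisting by an invariant Hecke character,
and this character is unique modulo characters $\eta\circ N_{L/E}$. By
the same theorem, two cusp forms over $E$ with the same cuspidal base
change differ by a character of $H$. This gives the last assertion.

The obstruction to writing an invariant character as
$\eta\circ N_{L/E}$ lies in the finite group $H^2(H,\C^\times)$. By
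Tate's theorem $H^2(G_E,\Q/\Z)=0$, so every class is the obstruction of
an invariant character $\psi$ of finite order. Choose one for each
class. The decomposition group at $w$ is cyclic, so above $w$ the
character $\psi$ has the form $\eta_w\circ N$. Extend $\eta_w$ to a
Hecke character $\eta$ of finite order, and divide $\psi$ by
$\eta\circ N_{L/E}$.
\end{proof}

Fix a finite place $v$ of $F$ at which $L$ and $\sigma$ are unramified,
and a place $w\mid v$ of $E$. Put $f=f(w/v)$, and let $f'$ be the
residue degree of $w$ in $L$. A descent normalized at $w$ is unramified
at $w$, and $t_w(\Sigma)^{f'}=t_v(\sigma)^{ff'}$. So for any numbering
$\gamma_1,\dots,\gamma_m$ of $t_v(\sigma)$ we can write
\begin{equation}\label{zeta}
t_w(\Sigma)=\{\zeta_1\gamma_1^f,\dots,\zeta_m\gamma_m^f\},
\qquad\zeta_i\in\mu_{f'}.
\end{equation}
Changing the normalized descent multiplies $t_w(\Sigma)$ by an element
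of $\mu_{f'}$. We shall prove that the $\zeta_i$ can be taken equal.
Call $\sigma$ \emph{separated} at $v$ if the $\gamma_i^{ff'}$ are
distinct. In that case \eqref{zeta} determines the $\zeta_i$.

Let $F_1/F^+$ be a solvable Galois extension, totally real or CM and
linearly disjoint from $L$. Suppose that the place below $v$ splits
completely in $F_1$ and that $\sigma_{LF_1}$ is cuspidal. We can
replace $F,E,L$ by their composita with $F_1$, the representations
$\sigma,\Sigma,\psi$ by their base changes, and $w$ by a place above
it. This changes none of $f$, $f'$, $[L:F]$, $t_v(\sigma)$,
$t_w(\Sigma)$. We call this operation an \emph{enlargement}.

\subsection{Cohomology over $E$}\label{cohomology}
Suppose that $E$ is totally imaginary and $\ell>m$. Let $\cO$ be the
ring of integers of a sufficiently large finite extension of $\Q_\ell$,
with residue field $k$. We assume that $\cO$ contains the square roots
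of all integers prime to $\ell$. Let $K=\prod_zK_z$ be a neat open
subgroup of $GL_m(\widehat{\cO}_E)$, maximal outside a finite set $S_E$
containing the places above $\ell$. Let $Y_K$ be the associated locally
symmetric space, and $\cV$ the local system given by an $\cO$-lattice
in an irreducible algebraic representation.

An \emph{auxiliary datum} consists of a finite abelian $\ell$-group
$\Delta$, a finite set $Q$ of places $z\notin S_E$ with
$q_z\equiv1\bmod\ell$, and for each $z\in Q$:
\begin{itemize}
\item a uniformizer $\varpi_z$ and a homomorphism
$\delta_z:k_z^\times\to\Delta$, where $k_z$ is the residue field;
\item an integer $1\leq a_z\leq m$ and elements
$\beta_{z,1},\dots,\beta_{z,m}\in k^\times$, such that
$\beta_{z,i}=\beta_{z,1}$ if and only if $i\leq a_z$.
\end{itemize}
Let $\xi$ be a character of $\Delta$. A cuspidal representation
$\Sigma$ of $GL_m(\A_E)$ has \emph{shape} $\xi$ if it is cohomological
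for $\cV$, has $K_z$-fixed vectors for $z\notin Q$, and satisfies the
following condition at each $z\in Q$. The component $\Sigma_z$ is an
irreducible principal series $\chi_1\times\dots\times\chi_m$; the
restriction of $\chi_i$ to the units is $\xi\circ\delta_z$ for
$i\leq a_z$ and trivial for $i>a_z$; and
$q_z^{(m-1)/2}\chi_i(\varpi_z)$ is an $\ell$-adic unit lifting
$\beta_{z,i}$.

\begin{lemma}\label{coh}
Let $P$ be a spherical Hecke operator over $\cO$, supported at
finitely many places outside $S_E$, which annihilates $H^*(Y_K,\cV)$.
Put $M=2\dim_kH^*(Y_K,\cV\otimes k)$. For every auxiliary datum with
$Q$ disjoint from the support of $P$, there is a monic polynomial
$G\in\cO[\Delta][X]$ with these properties:
\begin{enumerate}
\item[(i)] $G\equiv X^M$ modulo the augmentation ideal;
\item[(ii)] if $\Sigma$ has shape $\xi$, the eigenvalue of $P$ on
$\Sigma$ is a root of $\xi(G)$.
\end{enumerate}
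\end{lemma}

\begin{proof}
Put $\Lambda=\cO[\Delta]$. Let $K_0\subset K$ be obtained by taking
the standard parahoric of type $(a_z,m-a_z)$ at each $z\in Q$. Applying
$\delta_z$ to the determinant of the first block gives a homomorphism
$K_0\to\Delta$, hence a local system of free $\Lambda$-modules of rank
one. The complex $C=R\Gamma(Y_{K_0},\cV\otimes\Lambda)$ is perfect over
$\Lambda$, and $C\otimes^{\mathbf L}_\Lambda\cO$ is
$C_0=R\Gamma(Y_{K_0},\cV)$. We normalize the local system so that
specializing at $\xi$ gives the cohomology on which $K_0$ acts through
$\xi$.

For $1\leq j\leq m$, conjugation by ${\rm diag}(\varpi_z1_j,1_{m-j})$
preserves the determinant of the first block. So this matrix defines a
Hecke operator $U_{z,j}$ on $C$. These operators come from the positive
part of the Hecke algebra of the Levi subgroup, and they commute with
each other and with $P$ (see \cite[\S5]{T}, \cite[\S3]{MT}). Write
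$s_j$ for the $j$-th elementary symmetric function. With $a=a_z$, put
\[
u_{z,j}(X_1,\dots,X_m)=
\begin{cases}
s_j(X_1,\dots,X_a)& j\leq a,\\
X_1\cdots X_a\,s_{j-a}(X_{a+1},\dots,X_m)& j>a.
\end{cases}
\]
The $U_{z,j}$ generate a finite commutative $\Lambda$-algebra of
endomorphisms of $C$ in the derived category. Let $e$ be the idempotent
of this algebra which cuts out the residual eigenvalues
$u_{z,j}(\beta_{z,1},\dots,\beta_{z,m})$.

A representation $\Sigma$ of shape $\xi$ contributes to
$H^*(eC\otimes^{\mathbf L}_{\Lambda,\xi}\Qb)$. Indeed, its finite part
occurs in cohomology \cite[\S3.5]{C}. The Jacquet module of $\Sigma_z$
has the subquotient
$(\chi_1\times\dots\times\chi_a)\otimes(\chi_{a+1}\times\dots\times\chi_m)$.
Hence the $\xi$-eigenspace of the parahoric in $\Sigma_z$ contains a
vector on which each $U_{z,j}$ acts by
$q_z^{j(m-j)/2}u_{z,j}(\chi_1(\varpi_z),\dots,\chi_m(\varpi_z))$. These
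numbers have the prescribed reductions.

We now compare $eC_0$ with level $K$. Let $I\subset K_0$ be of Iwahori
level at $Q$. Put $W=\prod_zS_m$ and
$W_0=\prod_z(S_{a_z}\times S_{m-a_z})$. Since $q_z\equiv1\bmod\ell$,
the Iwahori--Hecke algebra at $z$ over $k$ is the group algebra
$k[X_1^{\pm1},\dots,X_m^{\pm1}]\rtimes S_m$. Since $\ell>m$,
\[ H^*(Y_{K_0},\cV\otimes k)=H^*(Y_I,\cV\otimes k)^{W_0}. \]
On this space $U_{z,j}$ acts as $u_{z,j}(X_1,\dots,X_m)$.
Corestriction to level $K$ followed by restriction acts as
$\sum_{s\in W/W_0}s$. On the image of $e$, the only eigenvalue of $X_i$
is $\beta_{z,1}$ if $i\leq a_z$, and $\beta_{z,1}$ is not an eigenvalue
if $i>a_z$. An element $s\notin W_0$ therefore moves this image into
other generalized eigenspaces of the $X_i$. So
$e\circ{\rm res}\circ{\rm cor}\circ e=e$ on cohomology with
coefficients in $\cV\otimes k$. By Nakayama's lemma,
$e\circ{\rm res}\circ{\rm cor}$ is an automorphism of $eC_0$.

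It follows that the minimal complex of free $\Lambda$-modules
representing $eC$ has total rank $b\leq M/2$. It also follows that $P$
annihilates $H^*(eC_0)$, because corestriction commutes with $P$. As
$\cO$ is a discrete valuation ring, $P^2$ is then null-homotopic on
$eC_0$. Lift the homotopy to the minimal complex. We find that $P^2$ is
represented on it by a chain map with entries in the augmentation
ideal. Let $\Phi$ be the characteristic polynomial of this map. By the
Cayley--Hamilton theorem, $G(X)=X^{M-2b}\Phi(X^2)$ satisfies (i) and
(ii).
\end{proof}

\subsection{Patching}\label{patching}
Keep the notation of \S\ref{descents}, with $m\geq2$. Consider the
following conditions on $\sigma$ and a prime $\ell$.
\begin{enumerate}
\item[(H1)] $F$ is imaginary, $v$ is split over $F^+$, and
$v\nmid\ell$. The representation $\sigma$ is regular algebraic,
conjugate self-dual, and unramified at $v$ and above $\ell$.
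\item[(H2)] We have $\ell\geq2(m+1)$, $\ell\nmid[L:F]$ and
$\mu_\ell\not\subset F$. The reduction $\bar r$ of $r(\sigma)$ is
absolutely irreducible on $G_{L(\mu_\ell)}$.
\item[(H3)] $F/F^+$ is unramified at all finite places, and
$4\mid[F^+:\Q]$. The places above $\ell$ and the places where $\sigma$
ramifies are split over $F^+$.
\end{enumerate}
Given (H1) and (H2), we can arrange (H3) by an enlargement. For this,
take $F_1$ totally real with suitable completions, and linearly
disjoint from the extension of $L(\mu_\ell)$ cut out by $\bar r$.

Fix a numbering $\bar\gamma_1,\dots,\bar\gamma_m$ of the reduction of
$t_v(\sigma)$. A numbering of $t_v(\sigma)$ is \emph{admissible} if it
lifts this one.

\begin{proposition}\label{key}
Assume {\rm(H1)--(H3)}. There is a tuple $(\zeta_i)\in\mu_{f'}^m$ with
both of the following properties.
\begin{enumerate}
\item[(i)] For every admissible numbering of $t_v(\sigma)$, some
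normalized descent of $\sigma$ satisfies \eqref{zeta} with this tuple.
\item[(ii)] There is a cuspidal $\sigma'$ on $GL_m(\A_F)$, separated at
$v$ and satisfying {\rm(H1)--(H3)}, such that some numbering of
$t_v(\sigma')$ and some normalized descent of $\sigma'$ satisfy
\eqref{zeta} with this tuple.
\end{enumerate}
\end{proposition}

The monodromy enters through the next lemma. Let $R_v=\cO[[X_{ij}]]$
be the ring of unramified liftings $\rho$ of $\bar r|_{G_{F_v}}$. Let
$\wt R_v$ classify such liftings together with a factorization
\[ \det\bigl(T-q_v^{(1-m)/2}\rho(\Frob_v)\bigr)=\prod_i(T-\gamma_i) \]
in which $\gamma_i$ lifts $\bar\gamma_i$. It is a local factor of a
splitting algebra, so it is finite and free over $R_v$.

\begin{lemma}\label{domain}
If $A$ is a complete noetherian local $\cO$-algebra with residue field
$k$, and $A$ is a domain, then $A\widehat\otimes_\cO\wt R_v$ is a
domain.
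\end{lemma}

\begin{proof}
Let $\mathcal X$ be the $\cO$-scheme of $m\times m$ matrices with an
ordered factorization of the characteristic polynomial into linear
factors. It is finite and flat over the space of matrices. So it is
flat over $\cO$, with Cohen--Macaulay fibres. The characteristic
polynomial map is smooth at regular matrices, so $\mathcal X$ is smooth
above them. The irregular matrices have codimension three in each
fibre. By Serre's criterion the fibres of $\mathcal X$ are
geometrically normal.

The normalization $A'$ of $A$ is a complete local domain, finite over
$A$. The scheme $\mathcal X_{A'}$ is normal and excellent, so its
completed local rings are domains. One of them is
$A'\widehat\otimes\wt R_v$. It contains $A\widehat\otimes\wt R_v$,
because $\wt R_v$ is finite and free over $R_v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1: the Taylor--Wiles system.} We recall what is constructed
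in \cite[Proposition 4.4 and the proof of Theorem 6.8]{T}, after
transferring $\sigma$ to a definite unitary group. Let $S$ be a finite
set of places of $F^+$ split in $F$. We require it to contain the
places above $\ell$, the place below $v$, the places below those where
$\sigma$ ramifies, and an auxiliary place making the level small. Let
$R_0$ be the universal ring of polarized deformations of $\bar r$
unramified outside $S$, with the following local lifting rings. Above
$\ell$ take the crystalline ring of the weight of $\sigma$. At $v$ take
$R_v$, with hyperspecial level. At the remaining places of $S$ take the
reduced $\ell$-torsion free quotient of the unrestricted ring. Let
$R^{\rm loc}$ be the completed tensor product of these local rings.

The localized space $H_0$ of algebraic modular forms is an
$R_0$-module. Its support contains the point $x:R_0\to\cO$ given by
$\sigma$. There are integers $q$ and $g$, and for each $N\geq1$ the
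following objects.

\begin{enumerate}
\item[(1)] A set $Q_N$ of $q$ places $u\notin S$ of $F^+$, split
completely in $L(\mu_{\ell^N})$. For each $u$, a place $\tilde u\mid u$
of $F$ and an eigenspace of the semisimple element
$\bar r(\Frob_{\tilde u})$ are chosen.

\item[(2)] A deformation ring $R_N$. It is defined like $R_0$, except
that at $\tilde u$ we allow the direct sum of a lifting of the chosen
eigenspace on which inertia acts by scalars, and an unramified lifting
of its complement. These scalars make $R_N$ an $\cO[\Delta_N]$-algebra,
where $\Delta_N$ is the maximal $\ell$-quotient of
$\prod_uk_u^\times$. The quotient of $R_N$ by the augmentation ideal is
$R_0$.

\item[(3)] An $R_N$-module $H_N$, finite and free over
$\cO[\Delta_N]$, with coinvariants $H_0$. The image $\T_N$ of $R_N$ in
${\rm End}(H_N)$ is reduced. Each $\Qb$-point $y$ of $\T_N$ comes from
a regular algebraic, conjugate self-dual, cuspidal $\sigma_y$ of the
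same weight as $\sigma$. It is unramified at $v$, above $\ell$, and
outside $S\cup Q_N$. Its conductor above $S$ is bounded independently
of $N$ and $y$.

\item[(4)] A surjection of $R^{\rm loc}$-algebras
\[ R_\infty=R^{\rm loc}[[x_1,\dots,x_g]]\longrightarrow
R_N^\square=R_N\widehat\otimes\mathcal T, \]
where $\mathcal T$ is the power series ring in the framing variables.
With $S_\infty=\mathcal T[[\Z_\ell^q]]$, we have
$\dim R_\infty=\dim S_\infty$.
\end{enumerate}

In \cite{T} the places of $Q_N$ are only required to split in
$F(\mu_{\ell^N})$. We check that they can be chosen to split in
$L_N=L(\mu_{\ell^N})$. Since $\ell>m$, the representation
$\bar r|_{G_{L_N}}$ is still absolutely irreducible. Its image is
therefore adequate, by the appendix to \cite{T}. The
$G_{L_N}$-invariants of $\ad\bar r(1)$ are the scalars. On them
$G_{F^+}$ acts by a non-trivial character, as $\mu_\ell\not\subset F$.
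The group $\Gal(L_N/F^+)$ is the product of a group of order prime to
$\ell$ and an $\ell$-group, so this character has no cohomology. Hence
a non-zero class $\kappa\in H^1(G_{F^+},\ad\bar r(1))$ stays non-zero
on $G_{L_N}$. As in \cite{T}, adequacy now gives $h\in G_{L_N}$ with
$\bar r(h)$ semisimple and with $\kappa(h)$ of non-zero trace on some
eigenspace of $\bar r(h)$. A place with Frobenius close to $h$ splits
in $L_N$ and removes $\kappa$ from the dual Selmer group, as required.

Put $H_N^\square=H_N\widehat\otimes\mathcal T$. Patching gives, along a
subsequence of the $N$, an $R_\infty$-module $H_\infty$ which is finite
and free over $S_\infty$, with the following properties. The action of
$S_\infty$ factors through the image of $R_\infty$. For each open ideal
$J\subset S_\infty$ and all large $N$,
\begin{equation}\label{patch}
H_\infty/J\simeq H_N^\square/J\quad\text{as $R_\infty$-modules}.
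\end{equation}
The maps $R_\infty\to R_N^\square\to R_0$ converge to a map
$\phi:R_\infty\to R_0$, through which $H_0$ is a quotient of
$H_\infty$. The depth of $H_\infty$ is $\dim R_\infty$, so its support
is a union of irreducible components of $\Spec R_\infty$. Choose one of
them, $Z$, containing $x\circ\phi$.

Let a tilde denote the result of adjoining the numbered roots
$\gamma_i$, as in the definition of $\wt R_v$. We have
$R_\infty=R'\widehat\otimes R_v=R'[[X_{ij}]]$ for some $R'$. Hence
$Z=\Spec A[[X_{ij}]]$ for a domain $A$ containing $\cO$. By Lemma
\ref{domain}, the inverse image $\wt Z$ of $Z$ in $\Spec\wt R_\infty$
is integral. It contains the points given by \emph{all} the admissible
numberings of $t_v(\sigma)$. The function
\[ D=\prod_{i\neq j}\bigl(\gamma_i^{ff'}-\gamma_j^{ff'}\bigr) \]
is a non-zero polynomial in the $X_{ij}$ over $\cO$, so it is non-zero
on $\wt Z$.

\smallskip
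\emph{Step 2: types.} A \emph{type} is an element
$\tau=(\psi,(\zeta_i))$ of the finite set $\Psi\times\mu_{f'}^m$. A
$\Qb$-point of $\wt\T_N$ is a point $y$ of $\T_N$ together with a
numbering of $t_v(\sigma_y)$ lifting $(\bar\gamma_i)$. Say that it has
type $\tau$ if $\sigma_y$ has a descent $(\Sigma,\psi)$ satisfying
\eqref{zeta}. We use the same language for the points of $\wt R_0$
above $x$. By \eqref{cusp} and Lemma \ref{descent}, every point of
$\wt\T_N$ has at least one type.

Let $\Theta$ be the set of types of those points of the $\wt\T_N$ at
which $D\neq0$. It suffices to find $\tau\in\Theta$ such that every
point of $\wt R_0$ above $x$ has type $\tau$. Suppose there is none.
For each $\tau\in\Theta$ choose a point $x_\tau$ above $x$ which does
not have type $\tau$.

The descents of the $\sigma_y$ with $\psi\in\Psi$ are all cohomological
for one local system $\cV$, since $E$ is totally imaginary and $\psi$
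has finite order. Their local parameters restrict over $L$ to those of
$(\sigma_y)_L\otimes\psi$. So away from $Q_N$ they are unramified
outside a fixed finite set not containing $w$. At the places of that
set their depths, and hence their conductors, are bounded. Thus there
is a level $K$ as in \S\ref{cohomology}, with $w\notin S_E$, such that
all of them have $K_z$-fixed vectors at every $z$ not above $Q_N$.

\smallskip
\emph{Step 3: an equation for each type.} Only finitely many systems
of spherical Hecke eigenvalues occur in $H^*(Y_K,\cV)\otimes\Qb$. By
Franke's theorem \cite{F}, each belongs to an isobaric representation
$\Sigma$. Choose a finite set $\mathcal P$ of places of $L$, lying
above neither $S$ nor $S_E$ and unramified for $\Psi$, which is large
enough for the following to hold. If one of these $\Sigma$ and some
$\psi\in\Psi$ satisfy
$t_{\mathfrak p}(\Sigma_L)=t_{\mathfrak p}(\sigma_L\otimes\psi)$ for
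all $\mathfrak p\in\mathcal P$, then
$\Sigma_L\simeq\sigma_L\otimes\psi$. In that case $\Sigma$ is cuspidal,
and $(\Sigma,\psi)$ is a descent of $\sigma$.

Let $\cH$ be the polynomial algebra over $\cO$ on symbols $A_j$ and
$B_{\mathfrak p,j}$, for $1\leq j\leq m$ and
$\mathfrak p\in\mathcal P$. Let them act as the spherical Hecke
operators over $E$ with eigenvalues $s_j(t_w(\Sigma))$ and
$s_j(t_{\mathfrak p}(\Sigma_L))$ on $\Sigma$. For large $N$, the set
$Q_N$ avoids the places below $S_E$ and $\mathcal P$. For such $N$, and
for $N=0$, define $\theta_{\tau,N}:\cH\to\wt R_N$ by
\begin{align*}
A_j&\longmapsto s_j(\zeta_1\gamma_1^f,\dots,\zeta_m\gamma_m^f),\\
B_{\mathfrak p,j}&\longmapsto\psi(\mathfrak p)^j\,
q_{\mathfrak p}^{\,j(1-m)/2}\,
\tr\wedge^jr^{\rm univ}(\Frob_{\mathfrak p}).
\end{align*}
At a point of type $\tau$ this gives the eigenvalues of the
corresponding descent. By the choice of $\mathcal P$ and $x_\tau$, the
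system $x_\tau\circ\theta_{\tau,0}$ does not occur in
$H^*(Y_K,\cV)\otimes\Qb$. So there is $P_\tau\in\cH$ which annihilates
$H^*(Y_K,\cV)$ and satisfies
\begin{equation}\label{nonzero}
x_\tau\bigl(\theta_{\tau,0}(P_\tau)\bigr)\neq0.
\end{equation}

Let $Q$ be the set of places of $E$ above $Q_N$. The places of $Q_N$
split completely in $L$. So at $z\in Q$, the component of a descent
$(\Sigma,\psi)$ of $\sigma_y$ is $\sigma_{y,\tilde u}$ or its dual,
twisted by an unramified character determined by $\psi$. By (2) and
local-global compatibility, $\Sigma$ has shape $y|_{\Delta_N}$ for an
auxiliary datum with group $\Delta_N$. This datum depends only on $N$
and $\psi$. Let $G_{\tau,N}$ be the polynomial which Lemma \ref{coh}
attaches to this datum and to $P_\tau$, and put
\[ g_{\tau,N}=G_{\tau,N}\bigl(\theta_{\tau,N}(P_\tau)\bigr)\in\wt R_N. \]
This element vanishes at every point of $\wt\T_N$ of type $\tau$. Its
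image in $\wt R_0$ is $\theta_{\tau,0}(P_\tau)^M$, which does not
depend on $N$.

\smallskip
\emph{Step 4: passage to the limit.} The product
$D\prod_{\tau\in\Theta}g_{\tau,N}$ is zero in $\wt\T_N$. To see this,
note that $\wt\T_N$ is flat over $\cO$, and that $\wt\T_N\otimes\Qb$ is
the product of its fibres over the points $y$ of the reduced ring
$\T_N$. The element $D$ comes from $\T_N$, so it is zero on the fibres
with $D(y)=0$. The other fibres are reduced, and each of their points
has a type in $\Theta$.

Lift $g_{\tau,N}$ to the compact ring $\wt R_\infty$. After passing to
a subsequence, the lifts converge to an element $g_\tau$. By
\eqref{patch}, $D\prod_\tau g_\tau$ annihilates
$H_\infty\otimes_{R_v}\wt R_v$. It therefore vanishes on $\wt Z$. On
the other hand, $\phi$ carries $g_\tau$ to
$\theta_{\tau,0}(P_\tau)^M$. By \eqref{nonzero}, $g_\tau$ is non-zero
at the point $x_\tau\circ\phi$ of $\wt Z$. We have a vanishing product
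of non-zero functions on the integral scheme $\wt Z$, which is a
contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

\begin{proposition}\label{scalar}
Let $\sigma$ on $GL_n(\A_F)$ satisfy {\rm(H1)--(H3)}, with
$\ell\geq2(2n+1)$. A descent normalized at $w$ satisfies
$t_w(\Sigma)=\zeta\,t_v(\sigma)^f$ for some $\zeta\in\mu_{f'}$.
\end{proposition}

\begin{proof}
Suppose first that $\sigma$ is separated at $v$. Write $t_w(\Sigma)$ as
in \eqref{zeta}. The numbering is arbitrary, so it is enough to show
that $\zeta_1=\zeta_2$.

Choose a totally real quadratic extension of $F^+$ in which the place
below $v$ and the places above $\ell$ split, and which is disjoint from
the extension of $L(\mu_\ell)$ cut out by $\bar r$. Let $F'$ be its
compositum with $F$, and let $v_1,v_2$ be the places of $F'$ above $v$.
Choose a unitary Hecke character $\chi$ of $F'$ with
$\chi^c=\chi^{-1}$ and with archimedean components $(z/\bar z)^s$,
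$s\in\frac n2+\Z$ \cite[Lemma 4.1.4]{CHT}. Take the two exponents above
each place of $F$ far apart. Then the automorphic induction
\[ \sigma^*={\rm AI}_{F'/F}(\sigma_{F'}\otimes\chi) \]
is regular algebraic and conjugate self-dual on $GL_{2n}(\A_F)$.

We may multiply $\chi$ by $\eta/\eta^c$ with $\eta$ of finite order.
This changes it by arbitrary characters of finite order at finitely
many places split over the real subfield, one from each conjugate
pair. So we can arrange the following.
\begin{itemize}
\item $\chi$ is unramified above $v$ and $\ell$.
\item For some place $u\nmid2\ell$ of $F$, split in $F'$ and unramified
for $L$ and $\sigma$, the character $\chi$ has order two on the units
at one place above $u$ and is unramified at the other.
\item The $\ell$-adic units $c_j=\chi(v_j)$ satisfy
$\gamma_1c_1\equiv\gamma_2c_2$ modulo the maximal ideal.
\item The $2n$ numbers $(\gamma_ic_j)^{ff'}$ are distinct.
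\end{itemize}
For the third condition, multiply $c_1$ by a root of unity of order
prime to $\ell$. For the fourth, multiply it further by one of large
$\ell$-power order.

The second condition and Mackey's criterion show that the residual
representation of $\sigma^*$ is absolutely irreducible on
$G_{L(\mu_\ell)}$. Thus $\sigma^*$ and $\sigma^*_L$ are cuspidal,
$\sigma^*$ satisfies (H1) and (H2), and it is separated at $v$. The
representation
\[ \Sigma^*={\rm AI}_{EF'/E}
\bigl(\Sigma_{EF'}\otimes(\chi\circ N_{EF'/F'})\bigr) \]
satisfies $\Sigma^*_L\simeq\sigma^*_L\otimes\psi$. So it is a
normalized descent of $\sigma^*$, and
\[ t_v(\sigma^*)=\{\gamma_ic_j\}_{i,j},\qquad
t_w(\Sigma^*)=\{\zeta_i(\gamma_ic_j)^f\}_{i,j}. \]

After an enlargement, Proposition \ref{key} applies to $\sigma^*$. Let
$(\zeta^*_{ij})$ be the tuple it provides. Part (i), for the displayed
numbering, gives $\zeta^*_{ij}=b\zeta_i$ for all $i,j$ and some
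$b\in\mu_{f'}$. Interchanging the congruent entries in positions
$(1,1)$ and $(2,2)$ gives another admissible numbering. For that one,
part (i) gives $\zeta^*_{11}=b'\zeta_2=\zeta^*_{21}$ for some
$b'\in\mu_{f'}$. Hence $b\zeta_1=b\zeta_2$, and $\zeta_1=\zeta_2$.

For general $\sigma$, take $(\zeta_i)$ and $\sigma'$ from Proposition
\ref{key}. The separated case, applied to $\sigma'$, shows that the
$\zeta_i$ are all equal. Part (i) then gives the result for $\sigma$.
\end{proof}

Now let $\pi$ be as in Theorem \ref{general}, and fix a descent
$(\Pi,\psi)$. Let $v$ be a finite place whose residue characteristic
$p$ is unramified for $L$, $\pi$, $\psi$ and the polarization
character. Let $w\mid v$. We claim that a descent of $\pi$ normalized
at $w$ has Satake parameter $\zeta\,t_v(\pi)^f$ with
$\zeta\in\mu_{f'}$.

Choose an imaginary quadratic field in which $p$ splits, and which is
ramified at some prime unramified for $L$ and $\pi$. Adjoining it is an
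enlargement. Afterwards $F$ is imaginary and $v$ is split over $F^+$.
By \cite[Lemma 4.1.4]{CHT}, the twist of $\pi$ by a suitable algebraic
Hecke character unramified at $v$ is conjugate self-dual. Call this
twist $\sigma$. Twisting does not affect the claim.

By \cite{PT} and \eqref{cusp}, $r(\sigma)|_{G_L}$ is irreducible for a
set of $\ell$ of positive density. By \cite[Proposition 5.3.2]{BGGT},
for $\ell$ in a set of density one, an irreducible member of a regular
compatible system of representations of $G_L$ has irreducible reduction
on $G_{L(\mu_\ell)}$. So (H1) and (H2) hold for some
$\ell\geq2(2n+1)$. After a further enlargement, Proposition
\ref{scalar} proves the claim.

Return to the original fields. By Lemma \ref{descent}, $\Pi$ is the
twist of a descent normalized at $w$ by a character $\eta$ of finite
order. This character is unramified at $w$, and
$\eta(w)^{f'}=\psi(\mathfrak w)$ for each of the $d/f'$ places
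$\mathfrak w\mid w$ of $L$. With $\epsilon_w=\zeta\eta(w)$ we obtain
\begin{equation}\label{eps}
t_w(\Pi)=\epsilon_w\,t_v(\pi)^f,\qquad
\epsilon_w^d=(\psi|_{\A_E^\times})(w).
\end{equation}
This proves (a).

For (b), let $\Gamma_w\subset\C^\times$ be the group of scalars which
preserve the multiset $t_v(\pi)^f$. Consider the integers $j$ for which
there is a Hecke character $\nu$ of $E$ with
$\epsilon_w^j\in\nu(w)\Gamma_w$ for almost all $w$. They form a
subgroup $\mathcal J$ of $\Z$. It contains $d$ by \eqref{eps}, and it
contains $n$ by comparison of central characters.

If $\pi^\vee\simeq\pi\otimes\mu$, then $\mathcal J$ also contains $2$.
For $(\Pi^\vee\otimes(\mu\circ N_{E/F})^{-1},\psi^{-1})$ is another
descent of $\pi$, with Satake parameters $\epsilon_w^{-1}t_v(\pi)^f$,
and by Lemma \ref{descent} it is a twist of $\Pi$.

Under either hypothesis of (b) we get $1\in\mathcal J$. If $\nu$ is the
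corresponding character, $\Pi\otimes\nu^{-1}$ satisfies \eqref{bc}.
This completes the proof of Theorem \ref{general}. \qed

\subsection{Proof of Theorem \ref{odd} and Corollary \ref{artin}}
Let $L/F$ be a finite solvable Galois extension containing $E$. If
$\pi\simeq\pi^\vee\otimes\chi$, then $\chi^n$ is the square of the
central character of $\pi$. As $n$ is odd, $\chi_v(-1)=1$ for all
$v\mid\infty$. So $\pi$ is polarizable.

Next we show that $\pi_L$ is cuspidal. Choose $\ell$ with $r=r(\pi)$
irreducible, and write $r\simeq r^\vee\otimes\mu$. The irreducible
constituents of $r|_{G_L}$ are distinct, by regularity, and $G_F$
permutes them transitively. Their number and their common dimension are
odd. So the involution $s\mapsto s^\vee\otimes\mu$ fixes one of them.
It commutes with $G_F$, and hence fixes all of them. At a given
embedding of $L$, the Hodge--Tate weights of each constituent are then
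symmetric about half the weight of $\mu$. Being odd in number, they
include this middle value. By regularity there is only one constituent,
and $\pi_L$ is cuspidal by \eqref{cusp}.

Theorem \ref{general}(b) now gives a cuspidal base change of $\pi$ to
every field between $F$ and $L$. It remains to prove the local
assertions. Twist $\pi$ to be unitary. Let $\varphi_v$ be the parameter
of $\pi_v$, let $\varphi_w$ be its restriction to $E_w$, and let
$\varphi'_w$ be the parameter of $\pi_{E,w}$. Since
$(\pi_E)_L\simeq\pi_L$, the parameters $\varphi_w$ and $\varphi'_w$
agree over $L$. In particular $\varphi'_w$ is tempered. They also have
the same determinant, by comparison of central characters.

At an archimedean place this suffices. By regularity and purity, a
parameter at a real place has just one constituent of dimension one. So
it is determined by its restriction to $\C^\times$ and its determinant.

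Let $v$ be finite, with $\pi_v$ having an Iwahori-fixed vector. We use
induction on $[L:F]$. Put $\mathcal G=\Gal(L/F)$, and let $V$ be a
non-trivial abelian normal subgroup. The representation $\Ind_H^{HV}1$
is a sum of distinct $V$-eigenlines, which $HV$ permutes. Hence
\[ \Ind_H^{\mathcal G}1\simeq\bigoplus_i\Ind_{H_i}^{\mathcal G}\chi_i \]
for characters $\chi_i$ of subgroups $H_i\supset V$. The assertion
holds by induction for the fields $E_i=L^{H_i}\subset L^V$.

Let $\xi$ be a Hecke character of $F$ of finite order, which we pull
back by the norm to extensions of $F$. Compare
\begin{align*}
L(s,\pi_E\otimes\xi)&\quad\text{with}\quad
\prod_iL(s,\pi_{E_i}\otimes\chi_i\xi),\\
L(s,\pi_E\times\pi_E^\vee\otimes\xi)&\quad\text{with}\quad
\prod_iL(s,\pi_{E_i}\times\pi_{E_i}^\vee\otimes\chi_i\xi).
\end{align*}
In each line the Euler factors agree outside a finite set of places of
$F$ which does not depend on $\xi$. Take $\xi$ trivial at $v$, and so
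ramified at the other finite places of this set that all the
$L$-factors there are $1$.

Divide the two functional equations. For $|{\rm Im}(s)|$ large, the
archimedean factors have no zeros or poles. By temperedness, the poles
of the factors $L(s)$ above $v$ lie in ${\rm Re}(s)\leq0$, and those of
the dual factors $L(1-s)$ lie in ${\rm Re}(s)\geq1$. Hence the factors
above $v$ on the two sides have the same poles for $|{\rm Im}(s)|$
large. They are reciprocals of polynomials in $q_v^{-s}$ with constant
term $1$, so they are equal. By the induction hypothesis this means
\begin{align*}
\prod_{w\mid v}L(s,\varphi'_w)&=\prod_{w\mid v}L(s,\varphi_w),\\
\prod_{w\mid v}L(s,\varphi'_w\otimes\varphi_w'^{\vee})&=
\prod_{w\mid v}L(s,\varphi_w\otimes\varphi_w^\vee).
\end{align*}

Regard parameters as representations of the Weil group times
$SL_2(\C)$, and write $\langle\ ,\ \rangle$ for $\dim{\rm Hom}$. The
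$L$-factor of a tempered parameter determines the multiplicity in it of
every irreducible parameter trivial on inertia. The parameter
$\varphi_v$ is a sum of these. So the first identity and Frobenius
reciprocity give
\[ \sum_{w\mid v}\langle\varphi'_w,\varphi_w\rangle=
\sum_{w\mid v}\langle\varphi_w,\varphi_w\rangle. \]
The order of the pole at $s=0$ in the second identity gives
$\sum_w\langle\varphi'_w,\varphi'_w\rangle=
\sum_w\langle\varphi_w,\varphi_w\rangle$. Therefore
$\sum_w\langle\varphi'_w-\varphi_w,\varphi'_w-\varphi_w\rangle=0$, and
$\varphi'_w\simeq\varphi_w$ for every $w\mid v$. Theorem \ref{odd} is
proved.

For Corollary \ref{artin}, Brauer's theorem gives
$\varrho=\sum_in_i\Ind_{G_{E_i}}^{G_F}\chi_i$, with characters $\chi_i$
and fields $E_i$ inside the solvable extension cut out by $\varrho$. By
Theorem \ref{odd},
\[ L^S(s,\pi\otimes\varrho)=
\prod_iL^S(s,\pi_{E_i}\otimes\chi_i)^{n_i}. \]
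If $\pi$ has Iwahori-fixed vectors everywhere, the same identity holds
for the completed functions. Each function on the right is the standard
$L$-function of a unitary cusp form on $GL_n$ with $n>1$. It is entire,
has no zero in ${\rm Re}(s)\geq1$, and satisfies the standard
functional equation once completed. For monomial $\varrho$ there is a
single factor, with exponent one. The corollary follows. \qed

\end{document}
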